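\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor*}{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\D}{\mathbb{D}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Geometrically Infinite Limit Sets Are Not Removable]{Limit Sets of Geometrically Infinite Kleinian Groups Are Not Removable}
\author{Claude}
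\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the limit set of a finitely generated, geometrically infinite Kleinian group is never conformally removable. Combined with a theorem of Luo, Mj and Mukherjee, this shows that a group in the closure of a Bers slice has a removable limit set exactly when it is geometrically finite. The main step is to realize an ending lamination by a second univalent function. We show that every lamination of the circle whose multiple points have zero logarithmic capacity is realized by a dense subset of the class $\Sigma$, and that ending laminations have this property.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rigidity problems have the same form on both sides of Sullivan's dictionary between Kleinian groups and rational maps. Two systems with the same combinatorics are often related by a homeomorphism of the sphere that is conformal off the limit set or Julia set, and one wants to conclude that this homeomorphism is a M\"obius map. A compact set $K\subset\Ch$ is \emph{conformally removable} if this conclusion holds for every homeomorphism of $\Ch$ that is conformal off $K$, whether or not it respects any dynamics.

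Many polynomial Julia sets are removable, including many dendrites \cite{Jon,JS,Kah}. Progress on the Kleinian side has come from comparing limit sets with Julia sets. Lazebnik, Makarov and Mukherjee \cite{LMM} identified the Bers compactification of an ideal polygon reflection group with a family of univalent functions, and showed that each of its limit sets is homeomorphic to a Julia set. Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN} used this to prove that these limit sets are removable. Luo, Mj and Mukherjee \cite{LuMM} then proved removability for every geometrically finite group on a Bers boundary. In the negative direction, Ntalampekos showed that all Sierpi\'nski carpets and all images of the Sierpi\'nski gasket under plane homeomorphisms are non-removable \cite{Nta19,Nta21,Nta26}.

These results leave open the case of a typical point of a Bers boundary. Such a group is totally degenerate \cite{Ber}. Its limit set is a dendrite, which is the quotient of the circle by the ending lamination \cite{Mj1,Mj2}. By the ending lamination theorem \cite{BCM}, the lamination determines the group within its Bers slice. Removability would be a form of this theorem with no group in it: the lamination alone would determine the Riemann map of the domain of discontinuity. We show that this fails for every degenerate group.

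\begin{thmx}\label{thmA}
Let $\Gamma$ be a finitely generated Kleinian group that is not geometrically finite. Then its limit set $\Lambda(\Gamma)$ is not conformally removable.
\end{thmx}

Since quasicircles are removable, Theorem~\ref{thmA} and \cite{LuMM} settle the problem for Bers compactifications.

\begin{cor*}
A group in the closure of a Bers slice has a conformally removable limit set if and only if it is geometrically finite.
\end{cor*}

The plan of the proof has a parallel in \cite{LMM}. There, a group on the Bers boundary is recorded by the lamination that its Riemann map induces on the circle. A second univalent function with a matching lamination is then found, and composing one function with the inverse of the other gives a homeomorphism between two fractals. The required identifications are created by pinching, that is, by quasiconformal deformations that bring prescribed boundary points together. In \cite{LMM} the two laminations are matched by a singular circle homeomorphism. We show that for an ending lamination they can be matched by the identity, so that the resulting homeomorphism is conformal off the limit set.

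This is possible because the endpoints of the leaves of an ending lamination form a set of zero logarithmic capacity (Proposition~\ref{polar_prop}). The realization theorem needs nothing else. Here $\Sigma$ is the class of normalized univalent functions on the exterior of the unit disk; the other terms are defined in Subsection~\ref{sigma_subsec}.

\begin{thmx}\label{thmB}
Let $\sim$ be a lamination of the circle whose multiple points form a set of zero logarithmic capacity. Then the functions in $\Sigma$ that realize $\sim$ are dense in $\Sigma$.
\end{thmx}

Laminations of zero capacity were studied in the theses of Leung \cite{Leu} and Gupta \cite{Gup}. They obtained a realization under further hypotheses, and the existence statement of Theorem~\ref{thmB} is conjectured in \cite{Gup}. The closest earlier work in method is that of Bishop \cite{Bis06,Bis07} on boundary interpolation and flexible curves. From it we borrow the idea of growing thin spikes at a set of zero capacity. The difficulty in our setting is that the multiple points are dense, so that any spike which closes up the long leaves tears open short ones. We overcome this by building each spike from many layers, arranged so that every leaf is stretched by essentially only one of them. The passage to the limit follows Bing's shrinking method \cite{Dav}.

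Some geometrically infinite groups have no totally degenerate subgroup. For these we find a subgroup whose domain of discontinuity is a packing by Jordan disks, and apply the same deformation to the packing (Proposition~\ref{packing_prop}). That auxiliary statement is close to the results of Ntalampekos cited above, and we make no claim of priority for it.

The paper is arranged as follows. Section~\ref{prelim_sec} fixes definitions and states the results that we quote. Section~\ref{pinch_sec} constructs the pinching deformation. Section~\ref{realize_sec} iterates it, first to prove Theorem~\ref{thmB} and then to treat packings. Section~\ref{limit_sec} estimates the capacity of an ending lamination and proves Theorem~\ref{thmA}.

\section{Preliminaries}\label{prelim_sec}

\begin{notation}
We write $\T=\partial\D$ and $\D^*=\Ch\setminus\Db$. The spherical distance is $d$, and $d(F,G)=\sup_z d(F(z),G(z))$ for maps. Diameters are spherical, except in Section~\ref{pinch_sec}, where they are Euclidean. All homeomorphisms preserve orientation.
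\end{notation}

\subsection{The Class $\Sigma$ and Laminations}\label{sigma_subsec}

The class $\Sigma$ consists of the conformal maps $f:\D^*\to\Ch$ with $f(z)=z+O(1/z)$ at $\infty$. It carries the topology of locally uniform convergence.

\begin{definition}
A \emph{lamination} is an equivalence relation $\sim$ on $\T$ that is closed in $\T\times\T$, and whose classes have pairwise disjoint convex hulls. A point of $\T$ is \emph{multiple} if its class contains another point. A function $f\in\Sigma$ \emph{realizes} $\sim$ if it extends continuously to $\T$ and, for $x,y\in\T$, we have $f(x)=f(y)$ exactly when $x\sim y$.
\end{definition}

Every $f\in\Sigma$ that extends continuously to $\T$ realizes some lamination. Given a lamination, let $\mathcal G$ be the partition of $\Ch$ into the convex hulls of the classes and the remaining single points. It is an upper semicontinuous decomposition into non-separating continua. Let $q:\Ch\to X=\Ch/\mathcal G$ be the quotient map, and fix a metric $d_X$ on the compact metrizable space $X$. We use Moore's theorem in its shrinking form.

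\begin{thm}[{\cite[\S\S13, 25]{Dav}}]\label{moore_thm}
Let $W$ be an open set containing all the non-degenerate elements of $\mathcal G$, and let $\varepsilon>0$. There is a homeomorphism $\psi$ of $\Ch$, equal to the identity off $W$, such that $d_X(q\circ\psi,q)<\varepsilon$ and $\diam\psi(A)<\varepsilon$ for all $A\in\mathcal G$.
\end{thm}

\subsection{Capacity and Thin Families}

We call a subset of $\T$ \emph{polar} if each of its compact subsets has zero logarithmic capacity. A compact set is polar if and only if every probability measure on it has infinite logarithmic energy. A countable union of compact polar sets is polar. See \cite{Ran} for these facts and for equilibrium measures.

\begin{definition}
A family $\mathcal A$ of compact subsets of $\Db$ is \emph{thin} if, for every $\delta>0$, the closure of $\bigcup\{A\in\mathcal A:\diam A\ge\delta\}$ meets $\T$ in a polar set.
\end{definition}

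\begin{rem}\label{thin_rem}
If the multiple points of a lamination form a polar set, then the hulls of its classes form a thin family. Indeed, the union of the hulls of diameter at least $\delta$ is compact and meets $\T$ only in multiple points. A sequence of compact subsets of $\Db$ whose diameters tend to zero is also thin, provided that each of them meets $\T$ in a countable set.
\end{rem}

\subsection{Kleinian Groups and Their Ends}\label{ends_subsec}

Let $\Gamma$ be a finitely generated, torsion-free, non-elementary Kleinian group with domain of discontinuity $\Omega(\Gamma)$. Let $(M,Q)$ be a relative compact core of $\mathbb H^3/\Gamma$ \cite{McC}. Thus $M$ is a compact irreducible $3$-manifold with $\pi_1(M)=\Gamma$, and $Q\subset\partial M$ is a union of annuli and tori that carry the parabolic elements.

We call the components of $\overline{\partial M\setminus Q}$ the \emph{sides} of $\Gamma$. Each side has negative Euler characteristic and faces one end of the complement of the cusps. A side is \emph{finite} or \emph{infinite} according as this end is geometrically finite or not. We use the following standard facts \cite{Mar}.
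\begin{itemize}
\item The group $\Gamma$ is geometrically finite if and only if all its sides are finite.
\item The components of $\Omega(\Gamma)$ correspond equivariantly to the components of the preimages of the finite sides in the universal cover of $M$.
\item The end facing a side $S$ lifts isometrically to the cover defined by the image of $\pi_1(S)$. So $S$ is also a side of that subgroup, of the same type.
\end{itemize}

Suppose that $(M,Q)=(S\times[0,1],\partial S\times[0,1])$. If both sides are finite, then $\Gamma$ is quasi-Fuchsian. If exactly one is finite, then $\Gamma$ is \emph{totally degenerate}. In that case $\Omega(\Gamma)$ is simply connected and dense in $\Ch$, and the infinite end has an \emph{ending lamination}, which is a compact geodesic lamination on the finite area hyperbolic surface $\Omega(\Gamma)/\Gamma$.

\begin{thm}[Mj \cite{Mj1,Mj2}]\label{mj_thm}
Let $\Gamma$ be totally degenerate. A Riemann map $\phi:\D^*\to\Omega(\Gamma)$ extends continuously to $\T$. If $x\neq y$ and $\phi(x)=\phi(y)$, then $x$ is an endpoint of a leaf of the lifted ending lamination, or a parabolic fixed point of the Fuchsian group $\phi^{-1}\Gamma\phi$.
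\end{thm}

The case of surfaces with punctures is treated in the appendix to \cite{Mj2}, by Das and Mj.

\begin{thm}\label{component_thm}
Let $\Gamma$ be a finitely generated Kleinian group.
\begin{enumerate}
\item For each $\varepsilon>0$, only finitely many components of $\Omega(\Gamma)$ have diameter greater than $\varepsilon$ \cite{Mas}.
\item If $A,B\le\Gamma$ are geometrically finite, then every point of $\Lambda(A)\cap\Lambda(B)$ lies in $\Lambda(A\cap B)$ or is a parabolic fixed point \cite{SS}.
\end{enumerate}
\end{thm}

\section{A Pinching Deformation}\label{pinch_sec}

In this section we prove the one analytic statement on which both theorems rest. It modifies a homeomorphism that is conformal only on $\{|z|\ge R\}$ into one that is conformal on all of $\D^*$. The large members of a thin family keep almost the same images, and the small members keep small images.

\begin{prop}\label{pinch_prop}
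Let $R>1$, let $P$ be a homeomorphism of $\Ch$ that is conformal near $\{|z|\ge R\}$, and let $\mathcal A$ be a thin family. For every $\eta\in(0,1)$ there are homeomorphisms $G$ and $P'$ of $\Ch$ with the following properties.
\begin{enumerate}
\item $G(z)=w(z)z$, where $|w|\ge1$ and $\dist(w,[1,R])<\eta$ everywhere, and $w(z)=1$ for $|z|\le1-\eta$.
\item Let $A\in\mathcal A$. If $\diam A\ge\eta$, then $|G(z)-z|<\eta$ on $A$. Otherwise $\diam G(A)<3R\eta$.
\item $d(P',P)<\eta$, and $P'\circ P^{-1}$ is conformal on $P(\{|z|<1-\eta\})$.
\item $P'\circ G$ is conformal on $\D^*$.
\end{enumerate}
\end{prop}

We first construct $G$. It maps $\D^*$ onto a domain that is essentially $\{|z|>R\}$, together with thin spikes reaching in towards $\T$.

\begin{lem}\label{spike_lem}
For every $a>0$ there is a homeomorphism $G$ of $\Ch$, conformal on $\D^*$, that satisfies (1) and (2), and for which $B:=G(\D^*)\cap\{|z|\le R\}$ has area less than $a$.
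\end{lem}

\begin{proof}
Put $L=\log R$. Fix a large integer $m$ and a small number $\beta\in(0,1)$ with $L\beta<1$. How large and how small will depend only on $R$, $\eta$ and $a$.

\smallskip
\noindent\emph{Step 1: the layers.} Let $\delta_1=\eta$. Suppose that $\delta_k$ has been chosen, where $1\le k\le m$. Let $Z_k$ be the closure of the union of the members of $\mathcal A$ of diameter at least $\delta_k$. The compact set $Z_k\cap\T$ is polar. It therefore lies in the interior of a finite union $E_k\subset\T$ of closed arcs whose capacity is positive and less than $e^{-1/\beta}$.

Let $\mu_k$ be the multiple of the equilibrium measure of $E_k$ whose potential
\[
V_k(\zeta)=\int\log\frac1{|\zeta-\xi|}\,d\mu_k(\xi)
\]
equals $1$ on $E_k$. Its mass satisfies $\|\mu_k\|<\beta$, and $-\beta\le V_k\le1$ on $\T$. The density of $\mu_k$ has only inverse square root singularities, so it lies in $L^{3/2}(\T)$. Hence the holomorphic function
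\[
W_k(z)=-\int\log(1-\xi/z)\,d\mu_k(\xi),\qquad z\in\D^*,
\]
extends continuously to $\T$, where $\re W_k=V_k$. On $\overline{\D^*}$ we have $-\beta\le\re W_k\le1$ and $|\im W_k|\le\pi\beta/2$.

Extend $V_k$ to $\Db$ by
\[
\tau_k(r\zeta)=\min\{1,\ V_k(\zeta)+C_k(1-r)\},\qquad 0\le r\le1,\ \zeta\in\T.
\]
The points of $Z_k$ that are close enough to $\T$ project radially into $E_k$. So for a large constant $C_k$ we have $\tau_k=1$ on $Z_k$ and on $\{|z|\le1-\eta/2\}$. The function $\tau_k$ is continuous and non-increasing in $r$. Choose $\delta_{k+1}<\delta_k$ so that $\tau_k$ oscillates by less than $1/m$ on every set of diameter less than $\delta_{k+1}$. This completes the induction.

\smallskip
\noindent\emph{Step 2: averaging.} Let $\mu$, $W$ and $\tau$ be the averages of the $\mu_k$, $W_k$ and $\tau_k$ over $k=1,\dots,m$. If $A\in\mathcal A$ has $\diam A\ge\eta$, then $\tau=1$ on $A$. We claim that
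\begin{equation}\label{osc}
\tau\text{ oscillates by at most }3/m\text{ on every }A\in\mathcal A.
\end{equation}
Suppose that $\delta_{k+1}\le\diam A<\delta_k$. For $i>k$ the function $\tau_i$ equals $1$ on $A$. For $i<k$ it oscillates on $A$ by less than $1/m$. The remaining function $\tau_k$ oscillates by at most $2$. Adding these bounds and dividing by $m$ gives \eqref{osc}. If $\diam A<\delta_{m+1}$, then every $\tau_i$ oscillates by less than $1/m$ on $A$, and \eqref{osc} holds again.

\smallskip
\noindent\emph{Step 3: the map.} On $\overline{\D^*}$ put $G(z)=Rz\,e^{-LW(z)}$. For $\zeta\in\T$ this reads
\[
G(\zeta)=R^{1-\tau(\zeta)}\alpha(\zeta),\qquad \alpha(\zeta):=\zeta e^{-iL\im W(\zeta)}.
\]
Differentiation gives
\[
\re\frac{zG'(z)}{G(z)}=1-\frac{L\|\mu\|}2+\frac L2\int\frac{|z|^2-1}{|z-\xi|^2}\,d\mu(\xi).
\]
Letting $|z|\to1$, we see that $\arg\alpha(e^{it})$ has distributional derivative
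\begin{equation}\label{arg}
\left(1-\tfrac12L\|\mu\|\right)dt+\pi L\,d\mu.
\end{equation}
So $\alpha$ is a homeomorphism of $\T$, and $G(\T)$ is a Jordan curve that is star-shaped about $0$. By the argument principle, $G$ maps $\D^*$ conformally onto the exterior of this curve.

On $\Db$ put
\[
G(r\zeta)=r\,R^{1-\tau(r\zeta)}\alpha_r(\zeta).
\]
Here $\alpha_r=\alpha$ for $r\ge1-\eta/2$, and $\alpha_r$ is the identity for $r\le1-\eta$. In between we interpolate the arguments linearly. For $r\le1-\eta/2$ we have $\tau=1$, so $G$ maps each circle homeomorphically onto itself. For $r\ge1-\eta/2$ it maps each radial segment monotonically into a ray, because $\tau$ is non-increasing in $r$. Thus $G$ is a homeomorphism of $\Ch$.

\smallskip
\noindent\emph{Step 4: the estimates.} The ratio $w=G(z)/z$ satisfies $1\le|w|\le R^{1+\beta}$ and $|\arg w|\le\pi L\beta/2$. This gives (1) when $\beta$ is small. Where $\tau=1$ we have $|w|=1$, which gives the first part of (2). By \eqref{osc}, if $m$ is large and $\beta$ is small, then $w$ oscillates by less than $\eta$ on each $A\in\mathcal A$. If $\diam A<\eta$, it follows that $\diam G(A)<(R+\eta)\eta+\eta\le3R\eta$.

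Finally, let $\tau_+=\max(\tau,0)$. Fubini's theorem gives $\int\tau_+(e^{it})\,dt\le C\|\mu\|$ for an absolute constant $C$. Using polar coordinates, \eqref{arg} and $\tau\le1$, we get
\[
\operatorname{area}B=\frac12\int_\T\left(R^2-R^{2-2\tau_+}\right)d\arg\alpha
\le R^2L\int_\T\tau_+\,d\arg\alpha\le R^2L(C+\pi L)\beta.
\]
This is less than $a$ when $\beta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pinch_prop}]
Homeomorphisms of surfaces can be smoothed. So there is a homeomorphism $\widetilde P$ with $d(\widetilde P,P)<\eta/2$ that agrees with $P$ on $\{|z|\ge R\}$ and on $\{|z|\le1-\eta\}$, and is a diffeomorphism near the annulus $\{1\le|z|\le R\}$.

Take $G$ and $B$ from Lemma~\ref{spike_lem}. By (1), the set $B$ lies in this annulus. Let $\Theta$ be the quasiconformal map fixing $0,1,\infty$ whose Beltrami coefficient equals that of $\widetilde P^{-1}$ on $\widetilde P(B)$ and vanishes elsewhere. Put $P'=\Theta\circ\widetilde P$. Then $P'$ is conformal on $G(\D^*)$, which is (4). On $P(\{|z|<1-\eta\})$ we have $P'\circ P^{-1}=\Theta$, and $\Theta$ is conformal there.

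The dilatation of $\Theta$ is bounded independently of $a$, and the area of $\widetilde P(B)$ tends to $0$ with $a$. Hence $\Theta$ tends uniformly to the identity as $a\to0$. For small $a$ we get $d(P',P)<\eta$.
\end{proof}

\section{Realizing Laminations and Packings}\label{realize_sec}

We now apply Proposition~\ref{pinch_prop} infinitely often. In each of the two applications we control both the maps and their inverses, so that no unwanted identifications appear in the limit.

\subsection{Laminations}

Fix a lamination $\sim$ whose multiple points form a polar set. Let $\mathcal G$, $q$ and $X$ be as in Subsection~\ref{sigma_subsec}. Let $\mathcal H$ be the set of homeomorphisms of $\Ch$ that are conformal on $\D^*$.

\begin{lem}\label{shrink_lem}
Let $H\in\mathcal H$ satisfy $\diam H(A)<\varepsilon$ for all $A\in\mathcal G$. Let $0<\varepsilon'<\varepsilon$, and let $C\subset\D^*$ be compact. Then there is $H'\in\mathcal H$ such that:
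\begin{enumerate}
\item $\diam H'(A)<\varepsilon'$ for all $A\in\mathcal G$,
\item $d(H',H)<2\varepsilon$, and $d(H'(z),H(z))<\varepsilon'$ for $z\in C$,
\item $d_X(q\circ H'^{-1},q\circ H^{-1})<\varepsilon'$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness there is $\kappa\in(0,\varepsilon'/2)$ such that
\begin{equation}\label{kappa}
d_X(q(z),q(z'))<\kappa\quad\Longrightarrow\quad d(H(z),H(z'))<\varepsilon.
\end{equation}
Choose $R>1$ so close to $1$ that $C\subset\{|z|>R\}$, and that for all $z\in\Ch$ and all $w$ with $|w-1|\le2(R-1)$ we have
\[
d_X(q(wz),q(z))<\kappa/2,\qquad d(H(wz),H(z))<\varepsilon'/2.
\]
Theorem~\ref{moore_thm} gives a homeomorphism $\psi$, equal to the identity on $\{|z|\ge\sqrt R\}$, such that $d_X(q\circ\psi,q)<\kappa/2$ and $\diam H(\psi(A))<\varepsilon'/2$ for all $A\in\mathcal G$.

Apply Proposition~\ref{pinch_prop} to $P=H\circ\psi$ and to the family of hulls, which is thin by Remark~\ref{thin_rem}. Take $\eta<R-1$ very small, and put $H'=P'\circ G\in\mathcal H$. Then $d(H',H\circ\psi\circ G)<\eta$.

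Let $A$ be a hull. Either $G$ moves the points of $A$ by less than $\eta$, or $G(A)$ has Euclidean diameter less than $3R\eta$. Since $P$ is uniformly continuous and was chosen before $\eta$, both cases give (1) for small $\eta$.

The choices of $R$ and $\psi$ give $d_X(q\circ\psi\circ G,q)<\kappa$. By \eqref{kappa}, $d(H',H)<\varepsilon+\eta$. The map $\psi$ is the identity on $G(C)$, so $d(H',H)<\varepsilon'/2+\eta$ on $C$. This proves (2). As $\eta\to0$, the uniform distance between $H^{-1}\circ H'$ and $\psi\circ G$ tends to $0$. Hence $d_X(q\circ H^{-1}\circ H',q)<\varepsilon'$ for small $\eta$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $f_0\in\Sigma$. For $r>1$ the function $f_0(rz)/r$ maps $\T$ onto an analytic Jordan curve, so it extends to a map $H_0\in\mathcal H$. It suffices to approximate $H_0$ on a given compact set $C\subset\D^*$.

Fix a small $\delta>0$. Put $\varepsilon_k=2^{-k}\delta$ for $k\ge1$, and let $\varepsilon_0$ exceed the diameter of the sphere. Apply Lemma~\ref{shrink_lem} repeatedly, with $(\varepsilon,\varepsilon')=(\varepsilon_k,\varepsilon_{k+1})$, to obtain $H_1,H_2,\ldots\in\mathcal H$. By (2) and (3), the maps $H_k$ converge uniformly to a continuous map $f:\Ch\to\Ch$, and the maps $q\circ H_k^{-1}$ converge uniformly to a continuous map $p:\Ch\to X$. On $C$ we have $d(f,H_0)<3\delta$.

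By (1), $f$ is constant on each element of $\mathcal G$. Passing to the limit in $(q\circ H_k^{-1})\circ H_k=q$ gives $p\circ f=q$. So the fibers of $f$ are exactly the elements of $\mathcal G$. In particular $f$ is conformal on $\D^*$, and two points of $\T$ have the same image exactly when they are equivalent.

Finally, we post-compose with the M\"obius map that puts $f|_{\D^*}$ in $\Sigma$. If $C$ contains a neighborhood of $\infty$, this M\"obius map tends to the identity as $\delta\to0$.
\end{proof}

\subsection{Packings by Jordan Disks}

\begin{prop}\label{packing_prop}
Let $D_1,D_2,\ldots$ be a non-empty, finite or infinite sequence of closed Jordan disks in $\Ch$ with disjoint interiors. Suppose that $\diam D_j\to0$ if the sequence is infinite, and that $D_j\cap D_k$ is countable for $j\ne k$. Then $\Ch\setminus\bigcup_j\Int D_j$ is not conformally removable.
\end{prop}

Let $\phi_j$ be a homeomorphism of $\Ch$ that maps $\D^*$ conformally onto $\Int D_j$. For $R>1$, the \emph{$R$-tracks} of $D_j$ are the sets $\phi_j(\{tz:1\le t\le R\})$ with $|z|\ge1$. We call a homeomorphism $h$ of $\Ch$ \emph{$\varepsilon$-good} if each index $j$ satisfies one of the following conditions.
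\begin{itemize}
\item[(i)] Both $D_j$ and $h(D_j)$ have diameter less than $\varepsilon$.
\item[(ii)] For some $R_j>1$, the map $h\circ\phi_j$ is conformal near $\{|z|\ge R_j\}$, and all $R_j$-tracks of $D_j$ and their images under $h$ have diameter less than $\varepsilon$.
\end{itemize}

\begin{lem}\label{good_lem}
Let $h$ be $\varepsilon$-good, and let $\varepsilon'>0$. There is an $\varepsilon'$-good homeomorphism $h'$ with $d(h',h)<2\varepsilon$ and $d(h'^{-1},h^{-1})<2\varepsilon$. If $h$ is conformal on $\Int D_1$, then $h'$ can be taken arbitrarily close to $h$ on $D_1$.
\end{lem}

\begin{proof}
Choose $n\ge1$ so that $D_k$ and $h(D_k)$ have diameter less than $\varepsilon'/2$ for $k>n$. If $j\le n$ does not satisfy (ii), redefine $h$ in $\Int D_j$ so that $h\circ\phi_j$ is conformal near $\{|z|\ge2\}$. This changes $h$ and $h^{-1}$ by less than $\varepsilon$. Call the new map $h_0$. It satisfies (ii) for every $j\le n$.

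We construct $h_1,\ldots,h_n$ in turn. Given $h_{j-1}$, apply Proposition~\ref{pinch_prop} with
\[
P=h_{j-1}\circ\phi_j,\qquad R=R_j,\qquad\mathcal A=\{\phi_j^{-1}(D_k):k\ne j\}.
\]
This family is thin by Remark~\ref{thin_rem}. Put $h_j=P'\circ G\circ\phi_j^{-1}$. Then $h_j$ is conformal on $\Int D_j$. Choose $R_j'>1$ so that the $R_j'$-tracks of $D_j$, and their images under $h_j$, have diameter less than $\varepsilon'/2$.

By taking $\eta$ small at this step, we can ensure the following, with errors as small as we please.
\begin{itemize}
\item[(a)] Let $k\le n$ and $k\ne j$. Then $h_j$ is close to $h_{j-1}$ on $D_k$. Moreover, $h_j\circ h_{j-1}^{-1}$ is conformal near the $h_{j-1}$-image of any prescribed compact subset of $\Int D_k$.
\item[(b)] For all $k>n$, the diameter of $h_j(D_k)$ exceeds that of $h_{j-1}(D_k)$ by at most a small error.
\item[(c)] For every $z$, either $h_j(z)$ is close to $h_{j-1}(z)$, or else there are points $z',z''$ on a common $R_j$-track of $D_j$ such that $z$ is close to $z''$ and $h_j(z)$ is close to $h_{j-1}(z')$.
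\end{itemize}
Indeed, (a) and (b) follow from parts (2) and (3) of the proposition, together with the fact that $G$ is the identity on $\{|z|\le1-\eta\}$. Property (c) follows from parts (1) and (3).

By (a) we can keep $h_j\circ\phi_k$ conformal near $\{|z|\ge R_k\}$ for $j<k\le n$, so the construction can continue. We can also keep it conformal near $\{|z|\ge R_k'\}$ for $k\le j$. By (a) and (b), the map $h'=h_n$ is then $\varepsilon'$-good.

To estimate the total displacement, use the metric
\[
d^*(z,z')=\max\{d(z,z'),\,d(h_0(z),h_0(z'))\}.
\]
By compactness, the $d^*$-diameters of the $R_j$-tracks for $j\le n$ are bounded by some $\varepsilon_1<\varepsilon$. Put $u_j=h_0^{-1}\circ h_j$. By (a), $u_{j-1}$ is close to the identity on $D_j$. So (c) shows that for every $z$, either $u_j(z)$ is close to $u_{j-1}(z)$, or $d^*(u_j(z),z)$ is at most $\varepsilon_1$ plus a small error. By induction, $d^*(u_n(z),z)<\varepsilon$ for all $z$. This says that $d(h_n,h_0)<\varepsilon$ and $d(h_n^{-1},h_0^{-1})<\varepsilon$.

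If $h$ is conformal on $\Int D_1$, take $R_1$ very close to $1$. Then the first step changes the map very little by (c), and the later steps change it very little on $D_1$ by (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{packing_prop}]
Let $g$ be a homeomorphism of $\Ch$ that is conformal on $\Int D_1$ but does not agree there with a M\"obius map. It is $\varepsilon$-good when $\varepsilon$ exceeds the diameter of the sphere. Iterating Lemma~\ref{good_lem} gives $2^{-k}\delta$-good homeomorphisms $g_k$, $k\ge1$, that converge uniformly together with their inverses. The limit $h$ is a homeomorphism.

Fix $j$. For large $k$, the index $j$ satisfies (ii) for $g_k$, with a radius that tends to $1$ as $k\to\infty$. So $h$ is conformal on $\Int D_j$. If $\delta$ is small and $g_1$ is close to $g$ on $D_1$, then $h$ is close to $g$ on $D_1$, and therefore is not a M\"obius map.
\end{proof}

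\section{Geometrically Infinite Limit Sets}\label{limit_sec}

We first prove Theorem~\ref{thmA} for totally degenerate groups. We then show that every other geometrically infinite group with non-empty domain of discontinuity has a subgroup to which either this case or Proposition~\ref{packing_prop} applies.

\subsection{The Capacity of an Ending Lamination}

Birman and Series \cite{BS} showed that simple geodesics have only polynomially many itineraries of a given length. For the leaves of a single lamination the count is linear, as it is for an interval exchange. Linear growth is just slow enough to force zero capacity.

\begin{prop}\label{polar_prop}
Let $\lambda$ be a compact geodesic lamination on a finite area hyperbolic surface $\D^*/F$, where $F$ is a Fuchsian group. The endpoints of the leaves of the lift of $\lambda$ form a countable union of compact polar subsets of $\T$.
\end{prop}

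\begin{proof}
Triangulate the surface by finitely many geodesic triangles. If there are cusps, use an ideal triangulation. Otherwise choose the vertices off the nowhere dense set $\lambda$. Every leaf crosses edges infinitely often in both directions, and always transversally.

Let $Y$ be the set of pairs consisting of a point of $\lambda$ on an edge and a direction of crossing. It is a finite union of linearly ordered sets, two for each edge. Following a leaf across one triangle defines a bijection $s:Y\to Y$. Leaves are disjoint, so the leaf segments that join two given sides of a triangle meet each of these sides in an interval of the ordering. Hence $Y$ is partitioned into a finite number $b$ of intervals, on each of which the exit side is constant and $s$ is a monotone bijection onto an interval.

Let $\mathcal P_n$ be the partition of $Y$ according to which of these $b$ intervals contain $y,s(y),\ldots,s^{n-1}(y)$. By induction, the members of $\mathcal P_n$ are intervals, and $s^n$ maps them monotonically onto pairwise disjoint intervals. Each division point of $\mathcal P_1$ cuts at most one of these images. So $\#\mathcal P_{n+1}\le\#\mathcal P_n+b$, and therefore $\#\mathcal P_n\le bn$.

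Now fix a lifted edge and a direction of crossing. Let $N\subset\T$ be the compact set of forward endpoints of the lifted leaves that cross this edge in this direction. Two such leaves that belong to the same member of $\mathcal P_n$ go on to cross the same $n$ edges. Since $\lambda$ is compact, it meets each edge in a segment of bounded length, and a leaf segment of unit length crosses boundedly many edges. So the two leaves start in a fixed compact set, and are still within bounded distance of each other after a length of at least $cn-C$, for constants $c,C>0$. It follows that $N$ is covered by $bn$ sets of diameter at most $C'e^{-cn}$.

Let $\nu$ be a probability measure on $N$. The Cauchy--Schwarz inequality gives
\[
(\nu\times\nu)\{(x,y):|x-y|\le C'e^{-cn}\}\ge\frac1{bn}.
\]
The sum of the right side over $n$ diverges, so $\iint\log\frac1{|x-y|}\,d\nu\,d\nu=\infty$. Thus $N$ is polar. There are countably many lifted edges, and this completes the proof.
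\end{proof}

\begin{prop}\label{degenerate_prop}
Let $\Gamma$ be totally degenerate. Every conformal map from $\Omega(\Gamma)$ into $\Ch$ is a locally uniform limit of homeomorphisms of $\Ch$ that are conformal off $\Lambda(\Gamma)$. In particular, $\Lambda(\Gamma)$ is not conformally removable.
\end{prop}

\begin{proof}
Conjugate $\Gamma$ so that $\Omega(\Gamma)$ has a Riemann map $\phi\in\Sigma$. By Theorem~\ref{mj_thm}, $\phi$ realizes a lamination $\sim$, and $\phi(\overline{\D^*})=\Ch$ because $\Omega(\Gamma)$ is dense. By Theorem~\ref{mj_thm} and Proposition~\ref{polar_prop}, the multiple points of $\sim$ form a polar set.

Suppose that $f\in\Sigma$ also realizes $\sim$. Then $f$ and $\phi$ have the same fibers on $\overline{\D^*}$. So $f\circ\phi^{-1}$ is a well-defined continuous injection of $\Ch$ into itself, and hence a homeomorphism. It is conformal on $\Omega(\Gamma)$. Up to post-composition with a M\"obius map, every conformal map on $\Omega(\Gamma)$ has the form $f_0\circ\phi^{-1}$ with $f_0\in\Sigma$. By Theorem~\ref{thmB} we can take $f$ arbitrarily close to $f_0$.
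\end{proof}

\begin{rem}
Theorem~\ref{thmB} also applies to a geometrically finite group on a Bers boundary, whose lamination has only countably many multiple points. This does not conflict with \cite{LuMM}. Such a group has further components in its domain of discontinuity, and the construction does not make the new map conformal on them.
\end{rem}

\subsection{Proof of Theorem~\ref{thmA}}

A set with a non-removable compact subset is non-removable, and the whole sphere is non-removable. By Selberg's lemma we may assume that $\Gamma$ is torsion-free, since passing to a subgroup of finite index changes neither the limit set nor geometric finiteness. Theorem~\ref{thmA} therefore follows from Propositions~\ref{packing_prop} and~\ref{degenerate_prop} together with the next statement.

\begin{prop}\label{subgroup_prop}
Let $\Gamma$ be finitely generated, torsion-free and geometrically infinite, with $\Omega(\Gamma)\ne\emptyset$. Then $\Gamma$ has a finitely generated subgroup $H$ such that either
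\begin{enumerate}
\item $H$ is totally degenerate, or
\item the components of $\Omega(H)$ are Jordan domains whose closures satisfy the hypotheses of Proposition~\ref{packing_prop}.
\end{enumerate}
\end{prop}

\begin{proof}
For a compact connected surface $S$, let $c(S)$ be three times its genus plus the number of its boundary components. Among all infinite sides of all finitely generated non-elementary subgroups of $\Gamma$, choose a side $S$ with $c(S)$ minimal. Let $H$ be the image of $\pi_1(S)$, and let $(M,Q)$ be a relative compact core for $H$. Then $S$ is an infinite side of $H$, and $\pi_1(S)\to\pi_1(M)$ is onto. Since $\Omega(H)\supset\Omega(\Gamma)$ is non-empty, $H$ also has a finite side.

\smallskip
\noindent\emph{The topology of $M$.} Let $T_1,\ldots,T_k$ be the components of $T=\overline{\partial M\setminus S}$. Compress $S$ in $M$ as far as possible, keeping its boundary fixed. This gives a relative compression body whose inner surfaces are incompressible and which carries all of $\pi_1(M)$. By van Kampen's theorem, each component of its complement is adjacent to exactly one inner surface and has the same fundamental group as that surface. Such a component is a product \cite[Chapter~10]{Hem}.

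Thus $M$ is obtained from $T\times[0,1]$ by attaching some number $g\ge k-1$ of $1$-handles to $T\times\{1\}$. Consequently
\begin{equation}\label{free}
H=\pi_1(T_1)*\cdots*\pi_1(T_k)*F_{g-k+1},\qquad c(S)=\sum_ic(T_i)+3(g-k+1),
\end{equation}
where $F_r$ is the free group of rank $r$. No $T_i$ is a sphere or a disk, so $c(T_i)\ge2$.

We have $Q\subset T$, and every side $S'\ne S$ is an essential subsurface of some $T_i$. In particular $S'$ is incompressible. Moreover $c(S')\le c(T_i)$, with equality only if $S'$ is isotopic to $T_i$. By \eqref{free}, there are two possibilities. Either $(M,Q)=(S\times[0,1],\partial S\times[0,1])$, and then $H$ is totally degenerate, or
\begin{equation}\label{smaller}
c(S')<c(S)\quad\text{for every side }S'\ne S.
\end{equation}
We assume \eqref{smaller} and prove (2).

\smallskip
\noindent\emph{The components are Jordan domains.} Let $S'\subset T_i$ be a side other than $S$, and put $A=\pi_1(S')\le H$. A parabolic element of $A$ is conjugate in $H$ into the fundamental group of a component of $Q$. By \eqref{free}, this component lies in $T_i$, and the conjugacy takes place in $\pi_1(T_i)$. Since $Q$ is disjoint from the interior of $S'$, the element is peripheral in $S'$.

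The surface $S'$ is a side of $A$ and has the same fundamental group. So the relative core of $A$ is $(S'\times[0,1],\partial S'\times[0,1])$. Both of its sides are finite, by \eqref{smaller} and the minimality of $c(S)$. Hence $A$ is quasi-Fuchsian. The stabilizer of each component $U$ of $\Omega(H)$ is conjugate to such a group $A$. So $U$ is a Jordan domain, bounded by the limit set of its stabilizer.

\smallskip
\noindent\emph{The contacts are countable.} Two distinct components $U,U'$ of $\Omega(H)$ correspond to two distinct lifts of sides to the universal cover of $M$. If these lifts lie in different components of the preimage of $T$, then their stabilizers intersect trivially, by the free product decomposition \eqref{free}. If they lie in the same component, then any element that preserves both must preserve the boundary line of the first lift that separates it from the second. In either case the stabilizers of $U$ and $U'$ have cyclic intersection.

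By Theorem~\ref{component_thm}(2), the set $\partial U\cap\partial U'$ is countable. By Theorem~\ref{component_thm}(1), the diameters of the components tend to zero. This proves (2), and completes the proof of Theorem~\ref{thmA}.
\end{proof}

\begin{thebibliography}{LMMN20}

\bibitem[BCM12]{BCM} J.~Brock, R.~Canary, and Y.~Minsky. The classification of Kleinian surface groups, II: The ending lamination conjecture. \emph{Ann. of Math.}, 176:1--149, 2012.

\bibitem[Ber70]{Ber} L.~Bers. On boundaries of Teichm\"uller spaces and on Kleinian groups, I. \emph{Ann. of Math.}, 91:570--600, 1970.

\bibitem[Bis06]{Bis06} C.~J. Bishop. Boundary interpolation sets for conformal maps. \emph{Bull. London Math. Soc.}, 38:607--616, 2006.

\bibitem[Bis07]{Bis07} C.~J. Bishop. Conformal welding and Koebe's theorem. \emph{Ann. of Math.}, 166:613--656, 2007.

\bibitem[BS85]{BS} J.~Birman and C.~Series. Geodesics with bounded intersection number on surfaces are sparsely distributed. \emph{Topology}, 24:217--225, 1985.

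\bibitem[Dav86]{Dav} R.~J. Daverman. \emph{Decompositions of Manifolds}. Academic Press, 1986.

\bibitem[Gup04]{Gup} V.~Gupta. \emph{Conformal laminations}. PhD thesis, California Institute of Technology, 2004.

\bibitem[Hem76]{Hem} J.~Hempel. \emph{3-Manifolds}. Annals of Mathematics Studies 86, Princeton University Press, 1976.

\bibitem[Jon95]{Jon} P.~W. Jones. On removable sets for Sobolev spaces in the plane. In \emph{Essays on Fourier Analysis in Honor of Elias M. Stein}, Princeton University Press, 1995.

\bibitem[JS00]{JS} P.~W. Jones and S.~Smirnov. Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.}, 38:263--279, 2000.

\bibitem[Kah98]{Kah} J.~Kahn. Holomorphic removability of Julia sets. Stony Brook IMS preprint, 1998.

\bibitem[Leu96]{Leu} H.~M. Leung. \emph{Conformal laminations on the circle}. PhD thesis, California Institute of Technology, 1996.

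\bibitem[LMM20]{LMM} K.~Lazebnik, N.~G. Makarov, and S.~Mukherjee. Bers slices in families of univalent maps. arXiv:2007.02429, 2020.

\bibitem[LMM26]{LuMM} Y.~Luo, M.~Mj, and S.~Mukherjee. Universality of the Basilica. arXiv:2601.13553, 2026.

\bibitem[LMMN20]{LMMN} M.~Lyubich, S.~Merenkov, S.~Mukherjee, and D.~Ntalampekos. David extension of circle homeomorphisms, welding, mating, and removability. arXiv:2010.11256, 2020.

\bibitem[Mar07]{Mar} A.~Marden. \emph{Outer Circles: An Introduction to Hyperbolic 3-Manifolds}. Cambridge University Press, 2007.

\bibitem[Mas74]{Mas} B.~Maskit. Intersections of component subgroups of Kleinian groups. In \emph{Discontinuous Groups and Riemann Surfaces}, Annals of Mathematics Studies 79, pages 349--367, 1974.

\bibitem[McC86]{McC} D.~McCullough. Compact submanifolds of 3-manifolds with boundary. \emph{Quart. J. Math. Oxford}, 37:299--307, 1986.

\bibitem[Mj14a]{Mj1} M.~Mj. Cannon--Thurston maps for surface groups. \emph{Ann. of Math.}, 179:1--80, 2014.

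\bibitem[Mj14b]{Mj2} M.~Mj. Ending laminations and Cannon--Thurston maps, with an appendix by S.~Das and M.~Mj. \emph{Geom. Funct. Anal.}, 24:297--321, 2014.

\bibitem[Nta19]{Nta19} D.~Ntalampekos. Non-removability of the Sierpi\'nski gasket. \emph{Invent. Math.}, 216:519--595, 2019.

\bibitem[Nta21]{Nta21} D.~Ntalampekos. Non-removability of Sierpi\'nski carpets. \emph{Indiana Univ. Math. J.}, 70:847--854, 2021.

\bibitem[Nta26]{Nta26} D.~Ntalampekos. CNED sets and Sobolev removability. arXiv:2612.05424, 2026.

\bibitem[Ran95]{Ran} T.~Ransford. \emph{Potential Theory in the Complex Plane}. Cambridge University Press, 1995.

\bibitem[SS92]{SS} P.~Susskind and G.~A. Swarup. Limit sets of geometrically finite hyperbolic groups. \emph{Amer. J. Math.}, 114:233--250, 1992.

\end{thebibliography}

\end{document}
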